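\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}
\title[Completeness for repulsive tails]{Sharp decay conditions for
$N$-body asymptotic completeness with repulsive tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
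We prove asymptotic completeness below the Enss--Derezi\'nski exponent
$\sqrt3-1$, for any number of particles, when the pair potentials have
repulsive tails. They may bind at short distances. For tails of size
$O(|x|^{-\mu})$ it is enough that $\mu>1/2$, and neutral pairs are
allowed. For $\mu\le1/2$ we treat tails with different rates, between
$|x|^{-\mu}$ and $|x|^{-\nu}$, and obtain completeness when
$\nu<2\mu/(1-\mu)$. An example made of two repulsive power laws shows
that neither threshold can be improved. The proofs use a Morawetz
multiplier which is convex in space and time, and Kato's smoothness
argument.
\end{abstract}
\maketitle

\section{Introduction}

We study the scattering theory of the many-body Hamiltonian
\begin{equation}\label{H}
H=\tfrac12p^2+\sum_\alpha V_\alpha(x^\alpha),\qquad p=-i\nabla,
\end{equation}
on $L^2(X)$. Here $X$ is a Euclidean space, spanned by finitely many
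nonzero subspaces $X^\alpha$, and $x^\alpha$ is the orthogonal projection
of $x$ on $X^\alpha$. This includes $N$ particles in $\R^d$, with any $N$,
$d$ and masses, once the free motion is removed. In that case $\alpha$
runs over the pairs which interact.

Throughout the paper $V_\alpha=V^c_\alpha+V^r_\alpha+V^s_\alpha$ is a sum
of real functions which satisfy the following conditions, for some
$0<\mu<1$, $\sigma\ge\mu$ and $R_0>0$.
\begin{itemize}
\item[i)] The core $V^c_\alpha$ is supported in $|x|\le R_0$, and
$V^c_\alpha(1-\Delta)^{-1}$ is compact on $L^2(X^\alpha)$.
\item[ii)] The other two terms are smooth, and for every $\beta$
\begin{equation}\label{decay}
|\partial^\beta V^r_\alpha(x)|\le C_\beta\la x\ra^{-\mu-|\beta|},\qquad
|\partial^\beta V^s_\alpha(x)|\le C_\beta\la x\ra^{-\sigma-|\beta|}.
\end{equation}
\item[iii)] The tail $V^r_\alpha$ is repulsive, in the sense that its
virial $\omega_\alpha=-x\cdot\nabla V^r_\alpha$ satisfies
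\begin{equation}\label{rep}
|x|^{|\beta|}|\partial^\beta V^r_\alpha(x)|\le C_\beta\,\omega_\alpha(x),
\qquad |x|\ge R_0,\quad|\beta|\ge1 .
\end{equation}
\end{itemize}
No sign is imposed on $V^c_\alpha$ or $V^s_\alpha$, and $V^r_\alpha=0$ is
allowed.

Let $X^a$ run over all sums of the spaces $X^\alpha$, including $\{0\}$.
Put $X_a=(X^a)^\perp$ and $x=x_a+x^a$, and write $\alpha\le a$ if
$X^\alpha\subset X^a$. Let $P^a$ be the projection on the closed span of
the eigenvectors of
$H^a=\frac12(p^a)^2+\sum_{\alpha\le a}V_\alpha$ in $L^2(X^a)$. Fix a
smooth nonincreasing function $j$, equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$. For $t\ge1$ the interaction between the clusters is
represented by
\begin{equation}\label{Ia}
I_a(t,x)=\sum_{\alpha\not\le a}(V^r_\alpha+V^s_\alpha)(x^\alpha)
\Big(1-j\big(t^{-1}|x^\alpha|\log 2t\big)\Big).
\end{equation}
Let $S_a(t,\xi)$ be the usual Hamilton--Jacobi phase of the one-body
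potential $I_a(t,x_a)$; see (B) in Section 2. We say that $H$ is
\emph{asymptotically complete} if the limits
\[
\Omega_a=\slim_{t\to+\infty}e^{itH}
\big(e^{-iS_a(t,p_a)}\otimes e^{-itH^a}P^a\big)
\]
exist and $L^2(X)=\bigoplus_a\Ran\Omega_a$. The term with $X^a=X$ consists
of the bound states. Negative times follow by complex conjugation.

Completeness was proved by Lavine \cite{L} for repulsive short range
potentials, and by Sigal and Soffer \cite{SS} for general short range
potentials; see also \cite{Gr} and \cite{Y1}. For long range potentials it
holds when $\mu>\sqrt3-1$. This is due to Enss \cite{E} for three
particles and to Derezi\'nski \cite{D} in general. Yafaev \cite{Y2} showed
that it may fail when $\mu<1/2$. Scattering for $\mu\le\sqrt3-1$ is listed
as an open problem in \cite{So2}. We find the critical exponents in the
case of repulsive tails.

\begin{theorem}\label{t1}
Assume i)--iii). If
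\begin{equation}\label{c1}
\mu>\max\Big\{\frac12,\frac{2}{2+\sigma}\Big\},
\end{equation}
then $H$ is asymptotically complete.
\end{theorem}

For $\sigma\ge2$ the condition is just $\mu>1/2$. For $V^r_\alpha=0$ and
$\sigma=\mu$ it is $\mu>\sqrt3-1$, so we recover Derezi\'nski's theorem
for smooth tails. Nothing is assumed about the eigenvalues or the
eigenfunctions of the subsystems.

The exponents in (\ref{c1}) were found for \emph{three} particles by Wang
\cite{W}. Other three-body results with $\mu>1/2$ are in \cite{Ge} and
\cite{Sk}. For general $N$, Kitada \cite{Ki} treats $\mu>1/2$ when the
pair potentials are smooth, everywhere nonnegative and without short range
part. The sign condition in \cite{W} and \cite{Ki} is on the potential and
ours is on the force, so Theorem \ref{t1} does not literally contain their
results. Its point is to allow any $N$ together with attractive cores, and
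hence with channels made of bound clusters.

Two examples are the following.
\begin{itemize}
\item[a)] $V_{ij}(x)=e_ie_j\la x\ra^{-\mu}$ plus any core and any smooth
tail of order $\sigma\ge2$, where $\mu>1/2$ and $e_i\ge0$. Some of the
particles may be neutral.
\item[b)] $V^r_\alpha(x)=c_\alpha(x/|x|)\,|x|^{-\nu_\alpha}$ for large
$x$, with $c_\alpha$ smooth and positive. These tails satisfy
(\ref{decay}) and (\ref{rep}) for $\mu\le\min\nu_\alpha$.
\end{itemize}

We turn now to $\mu\le1/2$. The lack of an effective condition which rules
out Yafaev's channels in this range is pointed out in \cite{Ki}. Our second
result gives such a condition: the rates of decay of the different pairs
must not be too far apart.

\begin{theorem}\label{t2}
Assume i)--iii), and suppose that for every $\alpha$
\begin{equation}\label{lower}
\omega_\alpha(x)\ge c|x|^{-\nu},\qquad|x|\ge R_0,
\end{equation}
with $c>0$. If
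\begin{equation}\label{c2}
\nu<\min\Big\{2,\ \sigma,\ \frac{2\mu}{1-\mu}\Big\},
\end{equation}
then $H$ is asymptotically complete.
\end{theorem}

Since $\mu<2\mu/(1-\mu)$, there is no lower limit on $\mu$. For instance,
in example b) with arbitrary cores and $V^s_\alpha=0$, any choice of the
exponents $\nu_\alpha$ in $[1/3,1)$ gives a complete system. Our last
result shows that the number $2\mu/(1-\mu)$ is the right one.

\begin{theorem}\label{t3}
Let $0<\mu<1/2$. If $\nu>2\mu/(1-\mu)$ is close enough to $2\mu/(1-\mu)$,
then
\begin{equation}\label{ex}
H=-\tfrac12(\partial_y^2+\partial_z^2)+\la y\ra^{-\nu}+\la z-y\ra^{-\mu}
\qquad\text{on }L^2(\R^2)
\end{equation}
is not asymptotically complete.
\end{theorem}

The operator (\ref{ex}) describes two particles on a line and a fixed
centre. It satisfies i)--iii) with $V^c_\alpha=V^s_\alpha=0$, and it
satisfies (\ref{lower}) with this $\nu$ and with all larger ones. Thus
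$2\mu/(1-\mu)$ cannot be increased in Theorem \ref{t2}, and $1/2$ cannot be
lowered in Theorem \ref{t1}. The mechanism is that of \cite{Y2}: an
escaping particle presses another one against a barrier. We do not decide
the cases of equality, and we make no claim for tails of arbitrary sign
with $\sigma\le\sqrt3-1$.

The proofs of Theorems \ref{t1} and \ref{t2} combine the multiplier method
of Morawetz \cite{M} with Kato's smoothness argument \cite{Ka}. A lower
bound on the virial serves to control low energies, as it does for one
particle in \cite{BRVV}. The convex functions adapted to the many-body
geometry come from Graf \cite{Gr} and Yafaev \cite{Y1}. From \cite{D} we
take the reduction to a time dependent problem and the use of convex
functions at a scale $t^\delta$; see also \cite{HS}, where commutator
expansions are developed. The hyperbolic tangent of the generator of
dilations was used as a monotone observable by Soffer \cite{So1}.

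The new step is the construction of a first order multiplier $G$ and a
cutoff $\chi$ such that both $\tanh G$ and $\tanh(G+\kappa\chi)$ increase
along the evolution, up to integrable errors. Their difference lives where
the clusters are small, and it detects every state whose clusters have zero
internal velocity. To reach the sharp exponents we absorb the higher
commutators in the first one, instead of estimating them in norm.

Sections 2, 3 and 4 contain the proofs of the three theorems, in that
order. The commutator identities are collected in Appendix 1, and the
convex functions are constructed in Appendix 2.

\medskip\noindent{\bf Notation.}
We write $\la x\ra=(1+|x|^2)^{1/2}$, and $A\approx B$ if
$cB\le A\le CB$. The norms of $L^2$ and of the Sobolev space $H^1$ are
$\|\cdot\|$ and $\|\cdot\|_1$. For a symmetric matrix,
$A[v,v']=v\cdot Av'$ and $A[v]=A[v,v]$. The Hessian in space is $\nabla^2$,
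the Hessian in time and space is $\Hess$, and $\nabla^\alpha$ is the
gradient in $x^\alpha$. The Heisenberg derivative for a Hamiltonian $H(t)$
is $\D=\partial_t+i[H(t),\cdot\,]$. For a solution $\psi(t)$ we put
$\la B\ra_t=\la\psi(t),B(t)\psi(t)\ra$.

\section{Repulsive tails}

We first estimate the motion inside the clusters, and then deduce Theorem
\ref{t1}. We use two known results, both valid for every $\mu>0$.
\begin{itemize}
\item[(A)] (\cite{D}, \cite[Section 6.6]{DG}.) Under i) and ii) there is a
vector $P^+$ of commuting self-adjoint operators, which commute with $H$,
such that $e^{itH}J(x/t)e^{-itH}\to J(P^+)$ strongly for every
$J\in C_0(X)$. Moreover $\one_{\{0\}}(P^+)$ is the projection on the closed
span of the eigenvectors of $H$.
\item[(B)] (\cite[Chapters 1 and 3]{DG}.) Let $I(t,z)$ be smooth and real,
with $|\partial_z^\beta I|\le C_\beta t^{-\mu-|\beta|}$ for all $\beta$,
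and let $u(t)$ be the propagator of $\frac12p^2+I(t,z)$. There is a real
phase $S(t,\xi)$, with $t^{-1}\nabla_\xi S\to\xi$ locally uniformly, such
that $u(t)^*e^{-iS(t,p)}$ converges strongly to a unitary operator. For
large $t$ one can take a solution of
$\partial_tS=\frac12\xi^2+I(t,\nabla_\xi S)$.
\end{itemize}
The derivatives of order $|\beta|$ of $I_a$ are
$O((t/\log2t)^{-\mu-|\beta|})$. Since (\ref{c1}) and (\ref{c2}) are strict,
we may decrease $\mu$ slightly and assume that
$|\partial_x^\beta I_a|\le C_\beta t^{-\mu-|\beta|}$.

\subsection{Estimates for the motion inside the clusters}
Fix $a$ with $Y=X^a\ne\{0\}$, and write $y=x^a$. In this subsection and
the next, $\alpha$ runs over $\alpha\le a$, and $\nabla$, $\Delta$,
$\partial^\beta$ act on $y$.

A smooth real function $W(t,x)$ is called \emph{admissible} if
\begin{equation}\label{adm}
|\partial_x^\beta W|\le C_\beta t^{-\mu-|\beta|}\ \text{ for all }\beta,
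\qquad W=0\ \text{ if }y=0\text{ or }|y|\ge2t .
\end{equation}
Let $U_W(t)$, with $U_W(1)=1$, be the propagator of
\[
\tfrac12p_a^2+H^a+I_a(t,x_a)+W(t,x),
\]
and let $\D_W$ be its Heisenberg derivative. The commutator of the last two
terms with the first two is $O(t^{-1-\mu})$ from $H^1$ to $L^2$. By
Gronwall's lemma and interpolation, $U_W(t)$ and $U_W(t)^*$ are uniformly
bounded on $H^2$ and $H^1$. The states with zero internal velocity form the
closed subspace
\[
\cZ_W=\big\{\psi:\ \|\one_{\{|y|\ge st\}}U_W(t)\psi\|\to0
\text{ for every }s>0\big\}.
\]

Let $r=m(y)$ be the convex function of Lemma \ref{lm} in Appendix 2, and
let $\theta_\alpha$ be the weights given there. We take $\epsilon_0$ in
that lemma so small that
$\epsilon_0|x||\nabla V^r_\alpha|\le\omega_\alpha/2$ for $|x|\ge R_0$. Then
\begin{equation}\label{push}
-\nabla m\cdot\nabla V^r_\alpha\ge c\,r^{-1}\theta_\alpha\omega_\alpha\ge0
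\qquad\text{for large }r,
\end{equation}
where $\omega_\alpha=\omega_\alpha(y^\alpha)$. For $\xi\in Y$ we write
\[
\xi_r=\nabla m\cdot\xi,\qquad \Gamma[\xi]=r\nabla^2m[\xi]+\xi_r^2 .
\]

The multiplier depends on two exponents $\nu$ and $\varepsilon$, to be
chosen later, with
\begin{equation}\label{par}
0<\nu<\min\{2,\sigma\},\qquad \delta:=\frac2{2+\nu}>1-\mu,\qquad
0<\varepsilon\le\delta,\qquad\varepsilon<\mu .
\end{equation}
Put $k=\nu/2<1$. Then $\delta(1+k)=1$ and $\delta(1+\nu)=2-\delta$. There
are also a large parameter $T$ and a truncation parameter
$1\le L<\infty$. Constants do not depend on $t$, $T$ or $L$ unless this is
indicated.

Let $\varepsilon_1=\varepsilon$ and $\varepsilon_2=\delta$, and define two
concave radii $q_1\le q_2$ by
\[
q_i(1)=T^\delta,\qquad q_i'(t)=t^{\delta-1}(1+t/T)^{\varepsilon_i-\delta}.
\]
Since $q_i'\le1$ and $1-\delta\le-tq_i''/q_i'\le1$, we have
\begin{equation}\label{q}
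q_i\approx T^\delta(1+t/T)^{\varepsilon_i},\qquad tq_i'\le q_i,\qquad
\frac{(q_i')^2}{q_i}\le\frac{q_i'}t\approx|q_i''|\le t^{\delta-2}.
\end{equation}

Fix a smooth function $\vartheta$ on $(0,\infty)$ with $\vartheta'>0$,
equal to $u^k$ for $u\le1$ and to $2-1/\log u$ for $u\ge e^2$. Let
$\Theta(u)=0$ for $u\le0$ and $\Theta'(u)=L^k\vartheta(u/L)$ for $u>0$.
Then, for $u>0$,
\begin{equation}\label{Theta}
\Theta'\approx\min\{u,L\}^k,\qquad
|\Theta^{(l+1)}|\le C_lu^{-l}\Theta',\qquad
\Theta''\ge\frac{c\,\Theta'}{u\log^2(e+u/L)} .
\end{equation}
Let $\varphi(s)=C\exp\big(-1/((s-1)(2-s))\big)$ on $(1,2)$, with integral
one. We set
\[
g_i(t,r)=\int_1^2\Theta\big(r-sq_i(t)\big)\varphi(s)\,ds,\qquad
w_i=\partial_rg_i,
\]
\[
g=g_1+g_2,\qquad w=w_1+w_2,\qquad\chi=j(r/q_1-2).
\]
These are smooth functions of $(t,y)$, and $g_i=0$ for $r\le q_i$. Our
multiplier is
\[
G_\kappa=\partial_tg+\tfrac12(\nabla g\cdot p+p\cdot\nabla g)+\kappa\chi,
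\qquad0\le\kappa\le1 .
\]

All the pointwise estimates below are made in the region $r\ge q_1(t)$. We
write $A\preceq B$ if, for all $\eta>0$ and $M>0$,
\[
A\le C_{\eta,M}\big(r^\eta B+r^{-M}\big).
\]
For quadratic forms this is understood on unit vectors. Such inequalities
can be multiplied, since all our quantities are bounded by powers of $r$.
Put $\Lambda=\log^2(e+r/L)$.

\begin{lemma}\label{lg}
For $l\ge0$,
\begin{equation}\label{gup}
|\partial_r^lw_i|\preceq\frac{w_i}{r^l},\qquad
|\partial_r^l\partial_tw_i|\preceq\frac{q_i'w_i}{r^{l+1}},\qquad
|\partial_r^l\partial_t^2g_i|\preceq\frac{t^{\delta-2}w_i}{r^l}.
\end{equation}
The same bounds hold as ordinary inequalities if $w_i$ is replaced on the
right by $C_l\min\{r,L\}^k$. Also $|\partial_tg|\le2w$, and for
$v=(\tau,\xi)\in\R\times Y$
\begin{equation}\label{glow}
\Hess g[v]\ge c\Big(\frac{w}{r\Lambda}\Gamma[\xi]
+\big(|q_1''|w_1+|q_2''|w_2\big)\tau^2\Big).
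\end{equation}
\end{lemma}

\begin{proof}
Drop the index $i$ and regard $g$ as a function of $(r,q)$. Its first
derivatives are $w=\int\Theta'(r-sq)\varphi\,ds$ and
$-\int\Theta'(r-sq)s\varphi\,ds$. We claim that
\[
|\partial_r^l\partial_q^ng|\preceq r^{1-l-n}w,\qquad l+n\ge1 .
\]
If $r\ge3q$, we differentiate $\Theta'$ and use (\ref{Theta}), since
$r-sq\ge r/3$. If $q\le r\le3q$, we take $r-sq$ as the variable of
integration. The remaining derivatives then fall on $\varphi/q$ or
$s\varphi/q$, and each of them gives a factor $1/q\approx1/r$. The claim
follows from (\ref{bump}) with $\lambda=r^\eta$. If we only use that the
derivatives of $\varphi$ are bounded, we get the version with
$\min\{r,L\}^k$. The chain rule and (\ref{q}) give (\ref{gup}).

Next,
\[
\Hess g[v]=w\nabla^2m[\xi]+\int\Theta''(r-sq)(\xi_r-sq'\tau)^2\varphi\,ds
+|q''|\tau^2\int\Theta'(r-sq)s\varphi\,ds .
\]
For every small $c_0>0$ we have $\Theta''\ge c_0\Theta'/(r\Lambda)$ in the
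integral. Hence the last two terms add up to at least
\[
\frac{c_0w}{r\Lambda}\Big(\frac{\xi_r^2}2-4(q')^2\tau^2\Big)+|q''|w\tau^2 .
\]
By (\ref{q}) the negative term is absorbed if $c_0$ is small.
\end{proof}

In the rest of this subsection and in the next we assume that, for large
$T$,
\begin{equation}\label{force}
w\big(r^{-1-\nu}+t^{\delta-2}\big)\le
C\Big(|q_1''|w_1+|q_2''|w_2+\frac wr\sum_\alpha\theta_\alpha\omega_\alpha\Big).
\end{equation}
The proofs of Theorems \ref{t1} and \ref{t2} differ only in the way
(\ref{par}) and (\ref{force}) are obtained. Define
\[
F=w\Big(r^{-1-\nu}+t^{\delta-2}+\frac1r\sum_\alpha\theta_\alpha\omega_\alpha\Big),
\]
\[
\cE[v]=\frac wr\Gamma[\xi]+F\tau^2,\qquad
\cE_\Lambda[v]=\frac w{r\Lambda}\Gamma[\xi]+F\tau^2 .
\]
From (\ref{push}), (\ref{glow}) and (\ref{force}) we obtain the basic
inequality
\begin{equation}\label{basic}
\Hess g[v]-\sum_\alpha\nabla g\cdot\nabla V^r_\alpha\,\tau^2\ge c\,\cE_\Lambda[v].
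\end{equation}

Let $\cS(\gamma)$ be the class of smooth real symmetric matrices $A(t,x)$
on $\R\times Y$, supported in $r\ge q_1$, such that
\[
|\partial^\beta A[v]|\preceq r^{-\gamma-|\beta|}\cE[v]
\qquad\text{for every }\beta .
\]
A scalar function $f$ is identified with the form $f\tau^2$. The second
order operator $\Op(A)$ is defined in Appendix 1. Put
$\varrho(t)=(T+t)^{-2}$. We have $r\ge T^\delta$,
$r\ge c(T+t)^\varepsilon$ and $\Lambda\le\log^2(e+r)$. Therefore, if
$A\in\cS(\gamma)$ with $\gamma>0$,
\begin{equation}\label{absorb}
|A[v]|\le o(1)\,\cE_\Lambda[v]+C\varrho(t)|v|^2,
\end{equation}
where $o(1)\to0$ as $T\to\infty$. If $\gamma$ is large enough, then
$|A|\le C\varrho(t)$, because $\cE[v]\le Cr^k|v|^2$.

In the next two statements, when $\kappa\ne0$, we only consider times such
that $4q_1(t)\le L$.

\begin{lemma}\label{lcalc}
Let $K[v]=\tau^2\partial_t\chi+\tau\nabla\chi\cdot\xi$, so that
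$\D_W\chi=\Op(K)$.
\begin{itemize}
\item[a)] $\Hess g\in\cS(0)$. If $4q_1\le L$, then $K\in\cS(0)$ and
$|K[v]|\le C\cE_\Lambda[v]$.
\item[b)] If $A\in\cS(\gamma)$, then $i[G_\kappa,\Op(A)]=\Op(A')$ with
$A'\in\cS(\gamma+1-k)$.
\end{itemize}
\end{lemma}

\begin{proof}
a) We have
\[
\Hess g_i[v]=\tau^2\partial_t^2g_i+2\tau\xi_r\partial_tw_i
+\xi_r^2\partial_rw_i+w_i\nabla^2m[\xi].
\]
By (\ref{dom2}) with $\lambda=r^\eta$,
\[
r^{2|\beta|}|\partial^\beta\xi_r|^2
+r^{1+|\beta|}|\partial^\beta\nabla^2m[\xi]|\preceq\Gamma[\xi].
\]
Now apply Leibniz's rule and (\ref{gup}). For the mixed term use also the
Cauchy--Schwarz inequality and the bound $(q_i')^2/r\le Ct^{\delta-2}$,
valid for $r\ge q_i$.

The form $K$ is supported in $3q_1\le r\le4q_1$. There $w\approx r^k$ and
$\Lambda\approx1$, so $F\ge c(r^{-1-k}+r^kt^{\delta-2})$. Considering
separately $r\le t^\delta$ and $r\ge t^\delta$, we see that $F\ge c/t$. On
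the other hand $|\partial_t\chi|\le Cq_1'/q_1\le C/t$, and
\[
|\tau\nabla\chi\cdot\xi|\le Cr^{-1}|\tau\xi_r|
\le C\big(r^{k-1}\xi_r^2+r^{-1-k}\tau^2\big).
\]
This gives $|K[v]|\le C\cE_\Lambda[v]$. The derivatives of $K$ are bounded
in the same way, using the estimate for $\partial^\beta\xi_r$.

b) Let $\pi$ be the projection of $\R\times Y$ on $Y$, and let
$B=\Hess g+2\kappa K\in\cS(0)$. By (\ref{id2}),
\[
A'=\nabla g\cdot\nabla A-A\pi B-B\pi A
+\tfrac12\operatorname{div}(\pi A\nabla\Delta g).
\]
The first term is in $\cS(\gamma+1-k)$ because
$|\partial^\beta\nabla g|\le Cr^{k-|\beta|}$. The spatial entries of
$\partial^\beta A$ are $\preceq wr^{-1-\gamma-|\beta|}$. So the derivatives
of the last term are $\preceq r^{-\gamma-1+k-|\beta|}\,wr^{-3}$, and
$wr^{-3}\le F$.

For the products, let $\cE'[v]=r^\eta\cE[v]+r^{-M}|v|^2$. This form is
positive definite, and on $Y$ it is at most $Cr^{\eta+k-1}|\xi|^2$. By
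polarization,
\[
|A[v,v']|^2\le Cr^{-2\gamma}\cE'[v]\cE'[v'],\qquad
|B[v,v']|^2\le C\cE'[v]\cE'[v'].
\]
The second inequality gives $|\pi Bv|^2\le Cr^{\eta+k-1}\cE'[v]$. The first
then gives
\[
|A[v,\pi Bv]|\le Cr^{-\gamma+\eta+k-1}\cE'[v].
\]
The same argument applies to $\partial^\beta A$ and $\partial^{\beta'}B$.
Since $\eta$ and $M$ are arbitrary, b) follows.
\end{proof}

\begin{proposition}\label{pmon}
There is $\kappa_0>0$ with the following property. Let $W$ be admissible,
let $T$ be large, and let $\kappa\in\{0,\kappa_0\}$. There are bounded
nonnegative forms $\cB_\kappa(t)$ on $H^1$ and a constant $C_0$, both
independent of $W$, such that
\begin{align}
\D_0\tanh G_\kappa&=\cB_\kappa-C_0\varrho(t)\la p\ra^2,\label{mon0}\\
\D_W\tanh G_\kappa&\ge\tfrac12\cB_\kappa-C\varrho(t)\la p\ra^2.\label{monW}
\end{align}
\end{proposition}

\begin{proof}
We have $\nabla^\alpha g=0$ for $|y^\alpha|\le cT^\delta$. Thus, for large
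$T$, the cores commute with $e^{isG_\kappa}$ and do not contribute. By
(\ref{id1}), $\D_WG_\kappa=\Op(A_W)$, where
\[
A_W=\Hess g+\kappa K-\nabla g\cdot\nabla
\Big(\sum_\alpha(V^r_\alpha+V^s_\alpha)+W\Big)-\tfrac14\Delta^2g .
\]
On the support of $\nabla^\alpha m$ we have $|y^\alpha|\approx r$. So
(\ref{rep}), (\ref{gup}) and (\ref{dom1}) give
\[
|\partial^\beta(\nabla g\cdot\nabla V^r_\alpha)|
\preceq r^{-1-|\beta|}w\theta_\alpha\omega_\alpha,
\]
and this term is in $\cS(0)$. Since $F\ge wr^{-1-\nu}$,
\[
\nabla g\cdot\nabla V^s_\alpha\in\cS(\sigma-\nu),\qquad
\Delta^2g\in\cS(2-\nu).
\]
On the support of $W$ we have $r\le Ct$, and hence
\[
|\partial^\beta\nabla W|\le Ct^{-1-\mu}r^{-|\beta|}
\le Ct^{\delta-2}r^{1-\delta-\mu-|\beta|}.
\]
So $\nabla g\cdot\nabla W\in\cS(\delta+\mu-1)$. By (\ref{par}) the number
\[
\gamma_0=\min\{\sigma-\nu,\ 1-k,\ \delta+\mu-1\}
\]
is positive. We conclude that $A_W\in\cS(0)$ and $A_W-A_0\in\cS(\gamma_0)$.
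If $\kappa_0$ is small and $T$ is large, then (\ref{basic}),
(\ref{absorb}) and Lemma \ref{lcalc} a) give
\begin{equation}\label{Apos}
A_W[v]\ge c\,\cE_\Lambda[v]-C\varrho(t)|v|^2 .
\end{equation}

The functions $\nabla^2g$, $\nabla\Delta g$, $\nabla\partial_tg$ and
$\nabla\chi$ are $O(T^{\delta(k-1)})$, so Lemma \ref{ltanh} applies. By
Lemma \ref{lcalc} b), the commutator of order $2l$ of $G_\kappa$ with
$\Op(A_W)$ comes from a matrix in $\cS(2l(1-k))$. We fix $n$ so large that
the one of order $2n$ is $O(\varrho(t))$ from $H^1$ to $H^{-1}$. Then
\[
\D_W\tanh G_\kappa=\sech G_\kappa\,\Op(\widetilde A_W)\sech G_\kappa
+O_{H^1\to H^{-1}}(\varrho(t)),
\]
with $\widetilde A_W-A_0\in\cS(\gamma_0)$. By (\ref{absorb}) and
(\ref{Apos}), for large $T$,
\[
\widetilde A_0\ge-C\varrho(t),\qquad
\widetilde A_W-\tfrac12\widetilde A_0\ge-C\varrho(t).
\]
The map $\Op$ preserves positivity, and $\sech G_\kappa$ is uniformly
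bounded on $H^1$. Hence the form $\cB_\kappa$ defined by (\ref{mon0}) is
nonnegative if $C_0$ is large, and (\ref{monW}) holds.
\end{proof}

\subsection{Comparison of the evolutions}

\begin{proposition}\label{pcomp}
Assume (\ref{par}) and (\ref{force}). If $W$ and $\widetilde W$ are
admissible and $\psi\in\cZ_W$, then
$\lim_{t\to\infty}U_{\widetilde W}(t)^*U_W(t)\psi$ exists and belongs to
$\cZ_{\widetilde W}$.
\end{proposition}

\begin{proof}
Only the existence of the limit needs a proof. Write $U=U_W$,
$\widetilde U=U_{\widetilde W}$, $\Phi^L_\kappa=\tanh G_\kappa$ and
$Q^L=\Phi^L_{\kappa_0}-\Phi^L_0$. We omit the superscript when $L=\infty$,
that is, when $\Theta'(u)=u^k$ for all $u>0$.

The group $e^{isG_\kappa}$ moves supports along the flow of $\nabla g$, and
$|\nabla g|\le Cr^k$ with $k<1$. Moreover $g$ does not depend on $L$ in the
region $r\le L$. So, for fixed $t$ and $T$, these groups converge strongly
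as $L\to\infty$. It follows that $\Phi^L_\kappa\to\Phi_\kappa$ strongly. By
Lemma \ref{ltanh} all these operators are uniformly bounded on $H^1$.

For $\psi\in H^1$ and $t<t'$, (\ref{monW}) gives
\begin{equation}\label{int}
0\le\frac12\int_t^{t'}\la\cB_\kappa\ra_s\,ds\le
\la\Phi^L_\kappa\ra_{t'}-\la\Phi^L_\kappa\ra_t+\frac{C\|\psi\|_1^2}{T+t},
\end{equation}
provided that $\kappa=0$ or $L\ge4q_1(t')$. The right hand side remains
nonnegative for $L=\infty$. Hence the bounded functions
$\la\Phi_\kappa\ra_t$ and $\la\Phi^L_0\ra_t$ have limits as $t\to\infty$.
By density this is true for every $\psi\in L^2$.

\medskip\noindent\underline{Step 1: $\widetilde U(t)^*Q(t)U(t)$ converges
strongly.}

By (\ref{id3}), $Q^L$ is an integral of operators
$e^{isG_\kappa}\chi e^{is'G_\kappa}$, $0\le\kappa\le\kappa_0$, against a
measure with an exponential moment. The range of such an operator is
supported in $r\le Cq_1(1+|s|)^{1/(1-k)}$. Therefore
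\begin{equation}\label{loc}
\|rQ^L(t)\|\le Cq_1(t)\le C_Tt^\varepsilon,\qquad L\le\infty .
\end{equation}
By (\ref{adm}), $|W|+|\widetilde W|\le Ct^{-1-\mu}r$. So $\widetilde WQ^L$
and $Q^LW$ are $O(t^{-1-\mu+\varepsilon})$. Let $\phi,\psi\in H^1$ and
$L\ge4q_1(t')$. By (\ref{mon0}), for $s\le t'$,
\[
\frac d{ds}\la\widetilde U\phi,Q^LU\psi\ra=\big\la\widetilde U\phi,
(\cB_{\kappa_0}-\cB_0+i\widetilde WQ^L-iQ^LW)U\psi\big\ra .
\]
We integrate over $[t,t']$ and apply the Cauchy--Schwarz inequality to the
forms $\cB_\kappa$. Then we use (\ref{int}) for both evolutions, and let
$L\to\infty$. The increment of $\la\widetilde U\phi,QU\psi\ra$ is found to
be at most
\[
C\|\phi\|_1\sum_{\kappa\in\{0,\kappa_0\}}
\Big(\la\Phi_\kappa\ra_{t'}-\la\Phi_\kappa\ra_t
+\frac{C\|\psi\|_1^2}{T+t}\Big)^{1/2}
+C_Tt^{\varepsilon-\mu}\|\phi\|\|\psi\| .
\]
Since $\varepsilon<\mu$, the family $\widetilde U^*QU\psi$ is Cauchy in
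$H^{-1}$. It is bounded in $H^1$, so it converges in $L^2$. This extends to
all $\psi\in L^2$ by density.

\medskip\noindent\underline{Step 2: if $L<\infty$ and $\psi\in\cZ_W$, then
$\la\Phi_0^L\ra_t\to0$.}

In this step the constants may depend on $T$ and $L$. Let $\Psi$ be smooth
and convex, equal to $u^2/2$ for $u\le1$ and affine for $u\ge2$. Put
$f=t\Psi(g/t)$ and $\zeta=(\partial_tg-g/t,\nabla g)$. Then
$\Hess f=\Psi'\Hess g+t^{-1}\Psi''\zeta\otimes\zeta$. By (\ref{id1}), with
$\kappa=0$,
\[
\D_W^2f=\Op(\Psi'A_W)+t^{-1}\Op(\Psi''\zeta\otimes\zeta)
+O\big(t^{-1}q_1^{k-1}+t^{-2}\big).
\]
The last term is $-\frac14(\Delta^2f-\Psi'\Delta^2g)$, and it is integrable
in time. The first derivatives of $f$ are bounded, so $\D_Wf$ is a
uniformly bounded form on $H^1$. Using (\ref{Apos}) we obtain, for
$\psi'\in H^1$,
\begin{equation}\label{zeta}
\int_1^\infty\big\|\one_{\{g\le t\}}
(\partial_tg-g/t+\nabla g\cdot p)U(t)\psi'\big\|^2\,\frac{dt}t<\infty .
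\end{equation}

Let $J=j(g/(st))$ with $0<s<1/2$. Both $\Delta g$ and $\nabla J$ tend to
zero uniformly. So (\ref{zeta}) implies that
$\liminf\|G_0JU\psi'\|\le2s\|\psi'\|$. Since $g\le C|y|$ and
$\psi\in\cZ_W$, we also have $(1-J)U\psi\to0$. As
$|\tanh u|\le\min\{1,|u|\}$, it follows that
\[
\liminf_{t\to\infty}\|\Phi^L_0U\psi\|\le\|\psi-\psi'\|+2s\|\psi'\| .
\]
The right hand side is as small as we wish. Since $\la\Phi^L_0\ra_t$ has a
limit, the limit is zero.

\medskip\noindent\underline{Step 3: conclusion.}

Let $\mathcal D$ be the closed subspace of those $\psi\in\cZ_W$ for which
$\widetilde U^*U\psi$ converges. By Step 1 with $\widetilde W=W$, the limit
$Q_T^+=\slim U^*QU$ exists. Thus $UQ_T^+\phi-QU\phi\to0$ for every $\phi$.
Step 1 and (\ref{loc}) now show that $\Ran Q_T^+\subset\mathcal D$.

Suppose that $\psi\in\cZ_W$ is a unit vector orthogonal to $\mathcal D$.
Then $\la\psi,Q_T^+\psi\ra=0$ for all large $T$. Approximating $\psi$ by
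vectors of $H^1$ in (\ref{int}), we find numbers $o(1)$, which tend to zero
as $T\to\infty$ uniformly in $L$ and in $t<t'$, such that
\[
\la\Phi^L_0\ra_t\le\la\Phi^L_0\ra_{t'}+o(1),\qquad
\la\Phi_{\kappa_0}\ra_t\ge\la\Phi_{\kappa_0}\ra_1-o(1).
\]
In the first inequality let $t'\to\infty$, use Step 2, and then let
$L\to\infty$. We get $\la\Phi_0\ra_t\le o(1)$. At time $1$ the operator
$G_{\kappa_0}$ acts as the constant $\kappa_0$ on functions supported in
$r<T^\delta$. Hence $\la\Phi_{\kappa_0}\ra_1=\tanh\kappa_0+o(1)$.
Altogether
\[
0=\la\psi,Q_T^+\psi\ra\ge\tanh\kappa_0-o(1),
\]
which is impossible. So $\mathcal D=\cZ_W$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
The sets
\[
X_a'=\{x\in X_a:\ x^\alpha\ne0\text{ for all }\alpha\not\le a\}
\]
form a partition of $X$. The potential
\[
W_a(t,x)=j(|x^a|/t)\big(I_a(t,x)-I_a(t,x_a)\big)
\]
is admissible. We keep the notation $U_W$ and $\cZ_W$ when $X^a=\{0\}$; in
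that case $W_a=0$. We say that $\psi(t)$ \emph{has velocity in} a compact
set $\mathcal K$ if its norm outside $t\mathcal O$ tends to zero for every
neighbourhood $\mathcal O$ of $\mathcal K$. The following reduction is
standard (\cite{Gr}, \cite{D}). We include its proof.

\begin{lemma}\label{lDS}
Let $U_1$, $U_2$ be the evolutions $e^{-itH}$ and $U_{W_a}(t)$, in either
order. If $\psi\in H^2$ and $U_1(t)\psi$ has velocity in a compact set
$\mathcal K\subset X_a'$, then $U_2(t)^*U_1(t)\psi$ converges.
\end{lemma}

\begin{proof}
Take $J$ and $h$ from Lemma \ref{lJ}, with
\[
\mathcal O=\{|x^a|<1,\ x^\alpha\ne0\text{ for all }\alpha\not\le a\}.
\]
Let $f$ be $J$ or $h$. Since $\nabla^\alpha f$ vanishes for small
$x^\alpha$, (\ref{id1}) gives, for both evolutions and large $t$,
\[
\D^2\big(tf(x/t)\big)=t^{-1}(p-x/t)\cdot\nabla^2f(x/t)\,(p-x/t)
+O(t^{-1-\mu}).
\]
The form $\D(th(x/t))$ is uniformly bounded on $H^1$. So for $f=h$ the time
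integral of the expectation of the first term is at most $C\|\phi\|_1^2$,
where $\phi$ is the initial datum. This is obtained first for Schwartz data
and then by Fatou's lemma.

Let $M(t)=\D(tJ(x/t))$. For large $t$ the two Hamiltonians agree on the
support of $J(x/t)$, so the derivative of $U_2^*MU_1$ is
$U_2^*(\D M)U_1$. Since $\pm\nabla^2J\le C\nabla^2h$, the Cauchy--Schwarz
inequality shows that $U_2^*MU_1\psi$ is Cauchy in $H^{-1}$. It is bounded
in $H^1$, so it converges in $L^2$.

Finally, $M-1$ is a first order operator with bounded coefficients, which
vanish for $x/t$ near $\mathcal K$, and $U_1\psi$ is bounded in $H^2$. By
interpolation $(M-1)U_1\psi\to0$.
\end{proof}

\begin{proposition}\label{pAC}
Assume i)--iii) and (\ref{par}). If (\ref{force}) holds for every $a$ with
$X^a\ne\{0\}$, then $H$ is asymptotically complete.
\end{proposition}

\begin{proof}
It is enough to show that $\Omega_a$ exists and that its range is
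$\Ran\one_{X_a'}(P^+)$. For $X^a=X$ this is (A). Otherwise, write
$\sim$ for equality up to a term which tends to zero in norm. The evolution
$U_0$ is a tensor product. By (A) applied to $H^a$ we have
$\cZ_0=\Ran(1\otimes P^a)$. By (B) the relation
\begin{equation}\label{free}
\big(e^{-iS_a(t,p_a)}\otimes e^{-itH^a}\big)\phi\sim U_0(t)\psi_0
\end{equation}
defines a unitary map $\phi\mapsto\psi_0$ of $\cZ_0$.

Let $\phi=u\otimes\phi^a$, where $\widehat u\in C_c^\infty(X_a')$ and
$\phi^a$ is an eigenvector of $H^a$. These vectors span a dense subspace of
$\cZ_0$. The left hand side of (\ref{free}) is bounded in $H^2$. It has
velocity in the support of $\widehat u$, because $t^{-1}\nabla S_a\to\xi$.
By Proposition \ref{pcomp}, $U_0\psi_0\sim U_{W_a}\psi_1$ for some
$\psi_1$, and the uniform bounds show that $\psi_1\in H^2$. By Lemma
\ref{lDS}, $U_{W_a}\psi_1\sim e^{-itH}\psi$ for some $\psi$. Hence
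$\Omega_a\phi=\psi$ exists and lies in $\Ran\one_{X_a'}(P^+)$.

Conversely, let $\psi\in H^2\cap\Ran\one_{\mathcal K}(P^+)$, with
$\mathcal K\subset X_a'$ compact. Such vectors are dense in
$\Ran\one_{X_a'}(P^+)$. By Lemma \ref{lDS},
$e^{-itH}\psi\sim U_{W_a}\psi_1$, and $\psi_1\in\cZ_{W_a}$ because
$\mathcal K\subset X_a$. By Proposition \ref{pcomp},
$U_{W_a}\psi_1\sim U_0\psi_0$ with $\psi_0\in\cZ_0$. By (\ref{free}),
$\psi$ is in the closed subspace $\Ran\Omega_a$.
\end{proof}

Assume now (\ref{c1}). Choose $\delta$ with
$\max\{1/2,2/(2+\sigma)\}<\delta<\mu$, and take $\nu=2/\delta-2$ and
$\varepsilon=\delta$. Then (\ref{par}) holds. We have $q_1=q_2$ and
$|q_i''|=(1-\delta)t^{\delta-2}$. Also $r\ge q_1\ge ct^\delta$ implies
$r^{-1-\nu}\le Ct^{\delta-2}$. This proves (\ref{force}), and the theorem
follows from Proposition \ref{pAC}. \hfill$\square$

\section{Tails with different rates of decay}

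When $\mu\le1/2$, one radius cannot grow both faster than $t^{1-\mu}$ and
more slowly than $t^\mu$. This is why the multiplier has two. Beyond $q_2$
the concavity of $q_2$ compensates the force exerted by the other clusters.
Between $q_1$ and $q_2$ the repulsion does it.

\subsection{Estimate for the force}

\begin{lemma}\label{lforce}
If (\ref{lower}) and (\ref{par}) hold with the same $\nu$, then
(\ref{force}) holds.
\end{lemma}

\begin{proof}
We have $\sum\theta_\alpha\ge1$, and $|y^\alpha|\approx r$ on the support
of $\theta_\alpha$. So for large $T$
\begin{equation}\label{f1}
wr^{-1-\nu}\le C\,\frac wr\sum_\alpha\theta_\alpha\omega_\alpha .
\end{equation}
It remains to bound $wt^{\delta-2}$. If $t\le T$, then
$|q_i''|\approx t^{\delta-2}$ for both values of $i$, and we are done.

If $t\ge T$, then $q_2\approx t^\delta$. For $r\le4q_2$ we have
$t^{\delta-2}\le Cr^{-1-\nu}$, and we use (\ref{f1}). For $r\ge4q_2$,
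(\ref{Theta}) gives
\[
w_1\le\Theta'(r)\le C\Theta'(r/2)\le Cw_2 .
\]
Hence $wt^{\delta-2}\le C|q_2''|w_2$.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
Take $\nu$ from (\ref{lower}) and $\varepsilon=\mu/2$. The inequality
$\nu<2\mu/(1-\mu)$ is equivalent to $\delta>1-\mu$. Also
$\varepsilon<1/2<\delta$. So (\ref{par}) holds, and the theorem follows
from Lemma \ref{lforce} and Proposition \ref{pAC}. \hfill$\square$

\section{Repulsive potentials with an extra channel}

Here $H$ is the operator (\ref{ex}). Put
\[
\lambda=\frac{1+\mu}{1+\nu},\qquad s=1-\lambda\Big(1+\frac\nu2\Big).
\]
The condition $\nu>2\mu/(1-\mu)$ means that $s>0$. As $\nu$ decreases to
$2\mu/(1-\mu)$, we have $s\to0$, $\lambda\to1-\mu$ and
$\lambda\nu\to2\mu<1$. So we may assume that
\begin{equation}\label{close}
0<s<\min\{1-\lambda,\ \lambda(2-\nu)\},\qquad\lambda\nu<1 .
\end{equation}

\subsection{Estimates for the classical flow}
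For large $z$ the two forces on $y$ balance near
$\ell=(\nu/\mu)^{1/(1+\nu)}z^\lambda$. Introduce
\[
u=y/\ell,\qquad v=\ell^{\nu/2}p_y,\qquad
\omega=\ell^{-1-\nu/2}\approx z^{s-1},
\]
\[
\mathcal V(u)=u^{-\nu}+\nu u-1-\nu,\qquad
E_0=\tfrac12v^2+\mathcal V(u)\qquad(u>0).
\]
The set $\{E_0\le3\}$ is compact in $\{u>0\}$. We work in this set, with
$2\le p_z\le3$. A dot denotes the derivative along the classical flow.

\begin{lemma}\label{lcl}
Let
\[
E=E_0-\frac{\lambda p_z}{z\omega}\Big(v+\frac{2+\nu}4(u-1)v\Big).
\]
Then $E=E_0+O(z^{-s})$ and, as $z\to\infty$,
\begin{equation}\label{Edot}
\dot E=-\frac{\lambda p_z}z\,\frac{2-\nu}4
\big(v^2+(u-1)\mathcal V'(u)\big)+o(1/z).
\end{equation}
Both estimates can be differentiated with $\partial_u$, $\partial_v$,
$\partial_{p_z}$ and $z\partial_z$. In particular $\dot E<0$ where
$1\le E\le2$, if $z$ is large.
\end{lemma}

\begin{proof}
We have $\dot p_z=O(z^{-1-\mu})$. Since $\nu\ell^{-1-\nu}=\mu z^{-1-\mu}$,
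\[
\dot p_y=\ell^{-1-\nu}\big(-\mathcal V'(u)+O(\ell^{-2}+\ell/z)\big).
\]
By (\ref{close}), $\omega(\ell^{-2}+\ell/z)=o(1/z)$. Therefore
\[
\dot u=\omega v-\frac{\lambda p_z}zu,\qquad
\dot v=-\omega\mathcal V'(u)+\frac{\lambda p_z}z\,\frac\nu2v+o(1/z).
\]
With $c=(2+\nu)/4$ this gives
\[
\dot E_0=\frac{\lambda p_z}z\Big(\frac\nu2v^2-u\mathcal V'\Big)+o(1/z),
\]
\[
\frac d{dt}\big(v+c(u-1)v\big)
=\omega\big(-\mathcal V'+cv^2-c(u-1)\mathcal V'\big)+O(1/z).
\]
The factor $\lambda p_z/(z\omega)$ is $O(z^{-s})$, and its derivative is
$O(z^{-1-s})$. Since $c-\nu/2=1-c=(2-\nu)/4$, we get (\ref{Edot}). The
errors come from Taylor expansions of the potentials, which can be
differentiated. Finally, $v^2+(u-1)\mathcal V'(u)$ is positive except at
$(u,v)=(1,0)$, where $E=0$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}
Take $0\le\chi_1\in C_c^\infty(2,3)$, equal to $1$ near $5/2$. Take
$\chi_2\in C_c^\infty(1,4)$, equal to $1$ on $[2,3]$ and monotone on each
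side of that interval. For large $t$ define the smooth symbol
\[
\phi_t=j(E)\,\chi_1(p_z)\,\chi_2(z/t)\quad\text{on }\{E_0\le3\},\qquad
\phi_t=0\quad\text{elsewhere}.
\]
It belongs to the class $\Sigma$ of symbols $b$ such that
\[
|\partial_z^{i}\partial_{p_z}^{l}\partial_y^{i'}\partial_{p_y}^{l'}b|
\le C\,t^{-i-\lambda i'+\lambda\nu l'/2}\qquad\text{for all }i,l,i',l'.
\]
The Planck constant of this class is $\hbar=t^{-\lambda(1-\nu/2)}$. We use
the Weyl calculus \cite[Sections 18.5 and 18.6]{Ho}. In particular, the
quantization $b^w$ of $b\in\Sigma$ is uniformly bounded, and
$b^w\ge-C\hbar$ if $b\ge0$.

We have
\[
\dot\phi_t=j'(E)\dot E\,\chi_1\chi_2
+t^{-1}j(E)\chi_1\chi_2'\,(p_z-z/t)+j(E)\chi_1'\chi_2\,\dot p_z .
\]
By Lemma \ref{lcl} and the choice of $\chi_2$, the first two terms are
nonnegative elements of $t^{-1}\Sigma$. The third is in
$t^{-1-\mu}\Sigma$. Hence $(\dot\phi_t)^w\ge-C(t^{-1}\hbar+t^{-1-\mu})$.

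We now compare $(\dot\phi_t)^w$ with $\D\phi_t^w$. The kinetic energy gives
no error. On the support of $\phi_t$ we have $y\approx t^\lambda$ and
$z-y\approx t$. Cut off the first potential smoothly to $y\ge ct^\lambda$
and the second to $z-y\ge ct$, with $c$ small. The discarded parts are
bounded and separated from the support of $\phi_t$. Integration by parts in
the kernel of $\phi_t^w$ shows that they contribute $O(t^{-\infty})$. For
the remaining parts, the Weyl expansion of the commutator has a remainder
of third order. The two remainders are
\[
O(t^{-\lambda\nu}\hbar^3)=O\big(t^{-1+s-\lambda(2-\nu)}\big)
\qquad\text{and}\qquad O\big(t^{-\mu-3+3\lambda\nu/2}\big).
\]
By (\ref{close}) there is $\gamma>0$ such that
\[
\D\phi_t^w\ge-Ct^{-1-\gamma}.
\]

At a large time $t_1$, let $\psi(t_1)$ be a normalized Gaussian centred at
$z=5t_1/2$, $p_z=5/2$, $u=1$, $v=0$. Take its widths to be $t_1^{1/2}$ in
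$z$ and $t_1^\lambda\hbar^{1/2}$ in $y$. Then $\la\phi^w\ra_{t_1}\to1$ as
$t_1\to\infty$. Fixing $t_1$ large, we obtain a solution with
$\la\phi^w\ra_t\ge1/2$ for all $t\ge t_1$.

Since $\lambda<1$, the operator $\phi_t^w$ is $O(t^{-\infty})$ on functions
supported where $x/t$ is at a fixed distance from
$\mathcal K=\{y=0,\ 1\le z\le4\}$. It follows that
$\one_{\mathcal K}(P^+)\ne0$. Now $\mathcal K\subset X_a'$, where
$X_a=\{y=0\}$. The operator $H^a=\frac12p_y^2+\la y\ra^{-\nu}$ has no
eigenvalues, by the virial theorem, so $\Omega_a=0$. Whenever $\Omega_b$
exists, its range is contained in $\Ran\one_{X_b'}(P^+)$, because
$t^{-1}\nabla S_b\to\xi$. Hence the nonzero subspace
$\Ran\one_{\mathcal K}(P^+)$ is orthogonal to all these ranges.
\hfill$\square$

\section{Appendix 1}

We collect the commutator identities used above. Let $\Pi_0=1$, and let
$\Pi_l$, $l\ge1$, be the components of the momentum in $Y$. For a real
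symmetric matrix $A$ on $\R\times Y$ put
\[
\Op(A)=\sum_{i,l\ge0}\Pi_iA_{il}\Pi_l .
\]
If $A\ge0$ pointwise, then $\Op(A)\ge0$. For a real function $g(t,y)$ and a
Hamiltonian $\frac12p^2+V$, the Morawetz identity reads
\begin{equation}\label{id1}
\begin{aligned}
\D g&=\partial_tg+\tfrac12(\nabla g\cdot p+p\cdot\nabla g),\\
\D^2g&=\Op(\Hess g)-\nabla g\cdot\nabla V-\tfrac14\Delta^2g .
\end{aligned}
\end{equation}

Let $G=\frac12(\nabla g\cdot p+p\cdot\nabla g)+u$, where $\nabla g$ and $u$
are real, smooth, and bounded with all their derivatives, locally uniformly
in $t$. Let $B$ be a symmetric matrix such that
$\pi B(\tau,\xi)=\nabla^2g\,\xi+\tau\nabla u$. Then
\[
i[G,\Pi]=-\pi B\Pi+\tfrac i2\nabla\Delta g .
\]
Using this for the right factor of $\Op(A)$, and its adjoint for the left
one, we get
\begin{equation}\label{id2}
i[G,\Op(A)]=\Op\big(\nabla g\cdot\nabla A-A\pi B-B\pi A\big)
+\tfrac12\operatorname{div}(\pi A\nabla\Delta g).
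\end{equation}

\begin{lemma}\label{ltanh}
Suppose that $\nabla^2g$, $\nabla\Delta g$ and $\nabla u$ are small enough
in $L^\infty$. Then $\tanh G$ and $\sech G$ are bounded on $H^1$ by a
constant which depends only on the dimension. Let $Z_0=\D G$ and
$Z_{l+1}=[G,Z_l]$, and suppose that all the $Z_l$ are bounded from $H^1$ to
$H^{-1}$. Then for $n\ge1$
\[
\Big\|\D\tanh G-\sech G\sum_{l<n}\frac{Z_{2l}}{(2l+1)!}\,\sech G
\Big\|_{H^1\to H^{-1}}\le C_n\|Z_{2n}\|_{H^1\to H^{-1}} .
\]
\end{lemma}

\begin{proof}
The operator $e^{isG}$ is the composition with the flow of $\nabla g$,
multiplied by a smooth factor. By the formula for $i[G,\Pi]$ and Gronwall's
lemma, its norm on $H^1$ is at most $e^{|s|}$. By duality the same holds on
$H^{-1}$.

Call a function of two real variables \emph{regular} if it has the form
\[
f(a,b)=\int e^{i(sa+s'b)}\,d\rho(s,s'),\qquad
\int e^{|s|+|s'|}\,d|\rho|<\infty .
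\]
For such $f$ put $\cT_f(Z)=\int e^{isG}Ze^{is'G}\,d\rho$. This map is
bounded on the operators from $H^1$ to $H^{-1}$, and on those from $H^1$ to
$L^2$. If $f$ and $(a-b)^lf$ are both regular, we mollify $\rho$ and
integrate by parts to obtain $\cT_{(a-b)^lf}(Z_0)=\cT_f(Z_l)$.

The Fourier transforms of $\sech a$ and $\sech^2a$ are $\pi\sech(\pi s/2)$
and $\pi s/\sinh(\pi s/2)$. So $\sech G$ is bounded on $H^1$, the functions
$(a-b)^l\sech a\sech b$ are regular, and so is
\[
f_0(a,b)=\frac{\tanh a-\tanh b}{a-b}
=\int_0^1\sech^2\big(\theta a+(1-\theta)b\big)\,d\theta .
\]
Let $\partial$ denote $\D$, or the commutator with $p$, or the derivative
with respect to a parameter. We apply Duhamel's formula to
$\tanh G=\int_0^\infty\sin(sG)/\sinh(\pi s/2)\,ds$ and find
\begin{equation}\label{id3}
\partial\tanh G=\cT_{f_0}(\partial G).
\end{equation}
The commutator with $p$ gives the bound for $\tanh G$ on $H^1$.

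Now $f_0=\sech a\,\sech b\,\sinh(a-b)/(a-b)$. By Taylor's formula,
\[
f_0=\sech a\sech b\sum_{l<n}\frac{(a-b)^{2l}}{(2l+1)!}+(a-b)^{2n}f_n,
\]
\[
f_n=\frac1{(2n)!}\int_0^1(1-\theta)^{2n}\sech a\,\sech b\,
\cosh\big(\theta(a-b)\big)\,d\theta .
\]
The Fourier transform of $e^{\pm\theta a}\sech a$ is
$\pi\sech(\pi(s\pm i\theta)/2)$. Its modulus is at most
$C(1-\theta)^{-1}e^{-\pi|s|/2}$. Hence $f_n$ is regular for $n\ge1$, and
the remainder in the statement is $\cT_{f_n}(Z_{2n})$.
\end{proof}

\section{Appendix 2}

We start from Graf's function \cite{Gr}, and take the gauge of one of its
sublevel sets to obtain a function of Yafaev's type \cite{Y1}. Besides the
usual properties we need (\ref{dir}), (\ref{dom1}) and (\ref{dom2}) below.

Let $Y$ be a Euclidean space spanned by subspaces $Y^\alpha$, and let
$Y^b$, $Y_b$ be defined as in the introduction. Fix $0<\epsilon_0<1$. For
small $\rho>0$ put $\rho_b=\rho^{\dim Y_b}$ and $\rho_*=\rho^{\dim Y}$. Let
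$\varphi(z)=C\exp(-1/(\rho_*-|z|^2))$ for $|z|^2<\rho_*$, extended by zero
and with integral one. Both this function and the function $\varphi$ of
Section 2 satisfy $|\partial^\beta\varphi|\le C_{\beta,s}\varphi^{1-s}$ for
$0<s<1$. Considering separately the points where
$\varphi\ge\lambda^{-1/s}$ and the others, we get
\begin{equation}\label{bump}
|\partial^\beta\varphi|\le C_{\beta,M}(\lambda\varphi+\lambda^{-M}),
\qquad\lambda\ge1,\quad M>0 .
\end{equation}

Define the convex functions
\[
\widetilde R(z)=\tfrac12\max_b\big(|z_b|^2+\rho_b\big),\qquad
R=\widetilde R*\varphi .
\]
For almost every $z$ the maximum is attained at a single $b=b(z)$, which
also maximizes $\rho_b-|z^b|^2$. We claim that, if $\rho$ is small,
\begin{equation}\label{sep}
|z^{b}|\le\sqrt{\rho_b}\le1,\qquad\text{and}\qquad
\sqrt{\rho_b}\le\tfrac14\epsilon_0|z^\alpha|\quad\text{if }\alpha\not\le b .
\end{equation}
The first part follows by comparison with the subspace $\{0\}$ in place of
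$Y^b$. For the second let $Y^{b'}=Y^b+Y^\alpha$. Comparison with $b'$ gives
$|z^{b'}|^2\ge\rho_{b'}-\rho_b\ge(\rho^{-1}-1)\rho_b$. On the other hand
$|z^{b'}|\le C(|z^b|+|z^\alpha|)$, with $C$ independent of $\rho$. This
proves the claim.

The Hessian of $\widetilde R$ is a nonnegative matrix valued measure, so it
dominates its absolutely continuous part. Therefore
\begin{equation}\label{R}
\nabla R(y)=\int z_{b(z)}\varphi(y-z)\,dz,\qquad
\nabla^2R(y)[\xi]\ge\int|\xi_{b(z)}|^2\varphi(y-z)\,dz .
\end{equation}
In particular $|\nabla R(y)-y|\le2$. Put
\[
\widetilde\theta_\alpha(y)=\int_{\{\alpha\not\le b(z)\}}\varphi(y-z)\,dz .
\]
If $\alpha\le b(z)$, then $(z_b)^\alpha=0$. If $\alpha\not\le b(z)$ and
$|y-z|^2<\rho_*$, then (\ref{sep}) gives $|y^\alpha|\ge\sqrt{\rho_*}$ and
$|(z_b)^\alpha-y^\alpha|\le2\sqrt{\rho_b}\le\epsilon_0|y^\alpha|$. Hence
\begin{equation}\label{Ralpha}
|\nabla^\alpha R-\widetilde\theta_\alpha y^\alpha|
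\le\epsilon_0\widetilde\theta_\alpha|y^\alpha|,\qquad
\widetilde\theta_\alpha=0\ \text{ for }|y^\alpha|<\sqrt{\rho_*}.
\end{equation}

\begin{lemma}\label{lm}
There is a convex function $r=m(y)$, homogeneous of degree one, and smooth
and positive for $y\ne0$, with the following properties.
\begin{itemize}
\item[a)] There are functions $0\le\theta_\alpha\le1$, homogeneous of
degree zero, with $\sum_\alpha\theta_\alpha\ge1$ and $\theta_\alpha=0$ for
$|y^\alpha|\le cr$, and a function $n\approx1$, such that
\begin{equation}\label{dir}
|nr\,\nabla^\alpha m-\theta_\alpha y^\alpha|
\le\epsilon_0\theta_\alpha|y^\alpha| .
\end{equation}
\item[b)] Let $\Gamma[\xi]=r\nabla^2m[\xi]+(\nabla m\cdot\xi)^2$. For all
$\beta$, $M$, $\lambda\ge1$ and $|\xi|=1$,
\begin{align}
r^{|\beta|}|\partial^\beta\nabla^\alpha m|
&\le C_{\beta,M}(\lambda\theta_\alpha+\lambda^{-M}),\label{dom1}\\
r^{2|\beta|}|\partial^\beta\nabla m\cdot\xi|^2
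+r^{1+|\beta|}|\partial^\beta\nabla^2m[\xi]|
&\le C_{\beta,M}(\lambda\Gamma[\xi]+\lambda^{-M}).\label{dom2}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
The set $\{R\le8\}$ is compact and convex, and $R(0)\le1$. Define $m$ by
$R(\hat y)=8$, where $\hat y=y/m(y)$. By convexity
$n=\hat y\cdot\nabla R(\hat y)\ge7$, so $m$ is smooth for $y\ne0$.
Differentiating twice we find, with $\xi_r=\nabla m\cdot\xi$,
\begin{equation}\label{dm}
\nabla m=n^{-1}\nabla R(\hat y),\qquad
r\nabla^2m[\xi]=n^{-1}\nabla^2R(\hat y)[\xi-\xi_r\hat y].
\end{equation}
Put $\theta_\alpha(y)=\widetilde\theta_\alpha(\hat y)$. We have
$|\hat y|>2$, so $|z|>1$ in the integrals which define $\theta_\alpha$. By
(\ref{sep}), $Y^{b(z)}\ne Y$ there. This gives $\sum\theta_\alpha\ge1$. The
rest of a) is (\ref{Ralpha}).

By homogeneity it is enough to prove b) for $r=1$. From (\ref{R}) and
(\ref{bump}),
\[
|\partial^\beta\nabla^\alpha R|\le
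C\int_{\{\alpha\not\le b(z)\}}|\partial^\beta\varphi(y-z)|\,dz
\le C(\lambda\theta_\alpha+\lambda^{-M}).
\]
Together with (\ref{dm}) this gives (\ref{dom1}).

By (\ref{dm}) we have $\nabla^2R[\xi]+(\nabla R\cdot\xi)^2\le C\Gamma[\xi]$.
Since $\nabla^2\widetilde R[\xi]$ is a nonnegative, locally finite measure,
(\ref{bump}) gives
\begin{equation}\label{d2}
|\partial^\beta\nabla^2R[\xi]|
\le\nabla^2\widetilde R[\xi]*|\partial^\beta\varphi|
\le C(\lambda\Gamma[\xi]+\lambda^{-M}).
\end{equation}
We polarize this inequality, with $\lambda^{1/2}$ in place of $\lambda$ and
a larger $M$. Together with the bound for $\nabla R\cdot\xi$ this gives,
for every $\beta$,
\begin{equation}\label{d1}
|\partial^\beta\nabla R\cdot\xi|^2\le C(\lambda\Gamma[\xi]+\lambda^{-M}).
\end{equation}
By (\ref{dm}), $\partial^\beta\nabla m\cdot\xi$ is a combination of the
linear forms in (\ref{d1}), with bounded coefficients independent of $\xi$.
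Likewise $\partial^\beta\nabla^2m[\xi]$ is a combination of the quadratic
forms in (\ref{d2}) and of products of two of those linear forms. This
proves (\ref{dom2}).
\end{proof}

\begin{lemma}\label{lJ}
Let $\mathcal K\subset X$ be compact and let $\mathcal O$ be an open
neighbourhood of it. There are $J\in C_c^\infty(\mathcal O)$, equal to $1$
near $\mathcal K$, a smooth convex function $h$, and $s>0$, such that:
\begin{itemize}
\item[a)] $\nabla^\alpha J=\nabla^\alpha h=0$ for $|x^\alpha|<s$, for every
$\alpha$;
\item[b)] $h-x\cdot\nabla h$ and all the derivatives of $h$ of positive
order are bounded;
\item[c)] $\pm\nabla^2J\le C\nabla^2h$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $Y=X$. Choose $J_0\in C_c^\infty(\mathcal O)$ equal to $1$ near
$\mathcal K$, and put
\[
J(x)=J_0\big(s_1\nabla R(x/s_1)\big),\qquad h(x)=\sqrt{R(x/s_2)} .
\]
Since $|s_1\nabla R(x/s_1)-x|\le2s_1$, the function $J$ is supported in
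$\mathcal O$ and equals $1$ near $\mathcal K$ if $s_1$ is small. Property
a) follows from (\ref{Ralpha}). Property b) holds because $R\ge\rho_*/2$
and $R-|x|^2/2$ is bounded with all its derivatives.

Let $\mathcal Q[\xi]$ be the last integral in (\ref{R}). The
Cauchy--Schwarz inequality gives
$(\nabla R\cdot\xi)^2\le(2R-\rho_*)\mathcal Q[\xi]$. Hence
\[
\nabla^2\sqrt R\,[\xi]=\frac1{2\sqrt R}
\Big(\nabla^2R[\xi]-\frac{(\nabla R\cdot\xi)^2}{2R}\Big)
\ge\frac{\rho_*}{4R^{3/2}}\,\mathcal Q[\xi].
\]
Take $2s_2<s_1\sqrt{\rho_*}$. If $b=b(z)$ occurs in $\mathcal Q$ at the
point $x/s_2$, then $|x^b|\le2s_2$ by (\ref{sep}). So, near $x$, the
function $J$ is independent of $x^\alpha$ for all $\alpha\le b$. It follows
that $|\nabla^2J(x)[\xi]|\le C|\xi_b|^2$. We average in $z$ and use that
$J$ has compact support. This gives c).
\end{proof}

\begin{thebibliography}{BRVV}

\bibitem[BRVV]{BRVV} J. A. Barcel\'o, A. Ruiz, L. Vega and M. C. Vilela,
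\textit{Weak dispersive estimates for Schr\"odinger equations with long
range potentials}, arXiv preprint (2008).

\bibitem[D]{D} J. Derezi\'nski, \textit{Asymptotic completeness of
long-range $N$-body quantum systems}, Ann. of Math. 138 (1993) 427--476.

\bibitem[DG]{DG} J. Derezi\'nski and C. G\'erard, \textit{Scattering Theory
of Classical and Quantum $N$-Particle Systems}, Springer, 1997.

\bibitem[E]{E} V. Enss, \textit{Long-range scattering of two- and
three-body quantum systems}, Journ\'ees \'Equations aux d\'eriv\'ees
partielles (1989) 1--31.

\bibitem[Ge]{Ge} C. G\'erard, \textit{Asymptotic completeness for
3-particle long-range systems}, Invent. Math. 114 (1993) 333--397.

\bibitem[Gr]{Gr} G. M. Graf, \textit{Asymptotic completeness for $N$-body
short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990)
73--101.

\bibitem[Ho]{Ho} L. H\"ormander, \textit{The Analysis of Linear Partial
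Differential Operators III}, Springer, 1985.

\bibitem[HS]{HS} W. Hunziker and I. M. Sigal, \textit{Time-dependent
scattering theory of $N$-body quantum systems}, Rev. Math. Phys. 12 (2000)
1033--1084.

\bibitem[Ka]{Ka} T. Kato, \textit{Wave operators and similarity for some
non-selfadjoint operators}, Math. Ann. 162 (1966) 258--279.

\bibitem[Ki]{Ki} H. Kitada, \textit{Wave operators and similarity for long
range $N$-body Schr\"odinger operators}, arXiv:1511.05137.

\bibitem[L]{L} R. Lavine, \textit{Completeness of the wave operators in the
repulsive $N$-body problem}, J. Math. Phys. 14 (1973) 376--379.

\bibitem[M]{M} C. S. Morawetz, \textit{Time decay for the nonlinear
Klein--Gordon equation}, Proc. Roy. Soc. A 306 (1968) 291--296.

\bibitem[SS]{SS} I. M. Sigal and A. Soffer, \textit{The $N$-particle
scattering problem: asymptotic completeness for short-range systems},
Ann. of Math. 126 (1987) 35--108.

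\bibitem[Sk]{Sk} E. Skibsted, \textit{Long-range scattering of three-body
quantum systems: asymptotic completeness}, Invent. Math. 151 (2003) 65--99.

\bibitem[So1]{So1} A. Soffer, \textit{Monotonic local decay estimates},
arXiv:1110.6549.

\bibitem[So2]{So2} A. Soffer, \textit{A new paradigm for scattering theory
of linear and nonlinear waves: review and open problem}, arXiv:2408.14269.

\bibitem[W]{W} X. P. Wang, \textit{On the three-body long-range scattering
problems}, Lett. Math. Phys. 25 (1992) 267--276.

\bibitem[Y1]{Y1} D. Yafaev, \textit{Radiation conditions and scattering
theory for $N$-particle Hamiltonians}, Comm. Math. Phys. 154 (1993)
523--554.

\bibitem[Y2]{Y2} D. Yafaev, \textit{New channels of scattering for
three-body quantum systems with long-range potentials}, Duke Math. J. 82
(1996) 553--584.

\end{thebibliography}
\end{document}
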